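\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{notation}{Notation}
\newtheorem*{overview}{Overview}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\dd{\,\mathrm{d}}
\def\cJ{{\mathcal J}}
\def\cL{{\mathcal L}}
\def\cS{{\mathcal S}}

\begin{document}

\title[The optimal decay exponent for asymptotic completeness]
{The optimal decay exponent for long-range asymptotic completeness and the failure of Morawetz estimates for three particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By work of Enss and Derezi\'nski, quantum $N$-body systems are asymptotically complete when the pair potentials decay like $|x|^{-\mu}$ with $\mu>\sqrt3-1$. Yafaev found counterexamples with $\mu<\frac12$. We prove that the exponent $\sqrt3-1$ is optimal. In every dimension and for arbitrary masses, we construct a three-particle system with an additional scattering channel. Its potentials are smooth and radial, and all their derivatives decay at the critical rate up to logarithms. In the new channel two particles separate like $t^{\sqrt3-1}$, up to a logarithm, and the Morawetz integral with weight $|x|^{-\tau}$ diverges for all $\tau\le\frac{1+\sqrt3}{2}$. This is a special case of a result in which the potentials decay at different rates.
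\end{abstract}

\maketitle

\section{Introduction}

For $d\ge2$ and $\tau\in(1,d)$, the escape of a free quantum particle to infinity is quantified by the inequality
\begin{equation}\label{e:KY}
\int_\R\int_{\R^d}\big||\nabla|^{1-\frac\tau2}e^{it\Delta}f(x)\big|^2\,\frac{\mathrm{d}x\,\mathrm{d}t}{|x|^\tau}\le C\|f\|_{L^2(\R^d)}^2,
\end{equation}
which is associated with the names of Morawetz \cite{Morawetz} and of Kato and Yajima \cite{KY}. Let $\Lambda$ be the Laplacian on $\mathbb S^{d-1}$. If $(1-\Lambda)^{\frac{\tau-1}{4}}$ is applied to the solution, the two sides of \eqref{e:KY} become comparable \cite{Hoshiro,FW}. Bez and Sugimoto \cite{BS} found the best constants in both directions and the data which attain them.

Since Kato's paper \cite{Kato}, a principal use of such inequalities has been to prove asymptotic completeness. Away from zero energy they survive the addition of a smooth long-range potential \cite{Lavine}. An angular version with the critical weight $\tau=1$ is the basis of Yafaev's proof \cite{Yafaev93} of completeness for short-range $N$-body systems, a theorem first obtained by Sigal and Soffer \cite{SS87} (see also \cite{Graf}). Here we determine the rate of decay at which completeness breaks down for long-range $N$-body systems.

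Consider $N$ particles in $\R^d$, $d\ge1$, with Hamiltonian
\[
H=-\sum_{i=1}^N\frac{1}{2m_i}\Delta_{x_i}+\sum_{i<j}V_{ij}(x_i-x_j)
\]
and the centre of mass removed. The potentials are real and smooth, and for some $\mu>0$ and all multi-indices $\gamma$ they satisfy
\begin{equation}\label{e:symbol}
|\partial^\gamma V_{ij}(x)|\le C_\gamma\langle x\rangle^{-\mu-|\gamma|}.
\end{equation}
A \emph{channel} consists of a partition of the particles into at least two clusters, together with an eigenfunction $\psi_{\mathrm{int}}$ of the internal Hamiltonian of the clusters ($\psi_{\mathrm{int}}=1$ if all clusters are single particles). Let $\mathbf z$ be coordinates for the cluster centres in which their kinetic energy is $-\Delta_{\mathbf z}$. A state $\psi$ belongs to the channel if, for some $g\in L^2$,
\begin{equation}\label{e:channel}
\lim_{t\to\infty}\big\|e^{-itH}\psi-\psi_{\mathrm{int}}\otimes e^{-iS(t,D_{\mathbf z})}g\big\|=0.
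\end{equation}
For $\mu>\frac12$ the usual phase $S$ is that of Dollard \cite{Dollard}. We allow any real $S(t,\mathbf p)$ which, off a closed null set, is $C^1$ in $\mathbf p$ and satisfies $t^{-1}\nabla_{\mathbf p}S\to2\mathbf p$ locally uniformly. The system is \emph{asymptotically complete} if the eigenfunctions of $H$ and the states belonging to channels span a dense subspace.

Enss \cite{Enss} proved completeness for $N=3$ and $\mu>\sqrt3-1$, and Derezi\'nski \cite{Derezinski} proved it for all $N$ with the same exponent (see also \cite{SS94} and the book \cite{DG}). For three particles, smaller exponents were reached under additional sign or virial hypotheses by Wang \cite{Wang}, G\'erard \cite{Gerard} and Skibsted \cite{Skibsted}. In the other direction, Yafaev \cite{Yafaev96} constructed incomplete three-particle systems with $\mu<\frac12$. To our knowledge it has remained open whether \eqref{e:symbol} implies completeness for any $\mu\in[\frac12,\sqrt3-1]$.

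We begin with our general result. Take $N=3$ and $V_{23}=0$. Let $x$ and $y$ be the multiples of $x_1-x_2$ and $\frac{m_1x_1+m_2x_2}{m_1+m_2}-x_3$ for which the kinetic energy is $-\Delta_x-\Delta_y$. Then
\begin{equation}\label{e:H}
H=-\Delta_x-\Delta_y+V(x)+I(y+\kappa x)\qquad\text{on }L^2(\R^{2d}),
\end{equation}
where $V$ and $I$ are dilates of $V_{12}$ and $V_{13}$, and $\kappa>0$ depends on the masses. Put
\[
\Gamma=\{(\omega,\eta)\in\mathbb S^{d-1}\times\R^d:\omega\cdot\eta>0\}.
\]

\begin{theorem}\label{t:main}
Let $d\ge1$, $\kappa>0$, $\beta\in(\frac12,1)$ and $\alpha=\frac2\beta-2$. Let $I$ be smooth, real and radial, with $I(y)=-|y|^{-\beta}(\log|y|)^2$ for $|y|\ge2$. There is a smooth real radial potential $V$ satisfying
\begin{equation}\label{e:Vbound}
|\partial^\gamma V(x)|\le C_\gamma\langle x\rangle^{-\alpha-|\gamma|}\big(\log(2+|x|)\big)^{6+10|\gamma|}\qquad\text{for all }\gamma,
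\end{equation}
and an isometry $\Omega:L^2(\Gamma)\to L^2(\R^{2d})$, such that the operator \eqref{e:H} has the following properties.
\begin{enumerate}
\item[(i)] $e^{-itH}\Omega=\Omega\,e^{-it|\eta|^2/4}$ for all $t\in\R$.
\item[(ii)] If $R(t)=t^\beta(\log t)^{-\frac{2\beta}{1+\beta}}$, then for every $\psi\in\operatorname{Ran}\Omega$
\[
\lim_{M\to\infty}\limsup_{t\to\infty}\big\|\mathbf 1_{\{|x|/R(t)\notin[1/M,M]\}}\,e^{-itH}\psi\big\|=0.
\]
\item[(iii)] $\operatorname{Ran}\Omega$ is orthogonal to every eigenfunction of $H$ and to every state belonging to a channel.
\end{enumerate}
\end{theorem}

The two decay rates agree, $\alpha=\beta$, exactly when $\beta=\sqrt3-1$. This case gives the optimality of Derezi\'nski's theorem.

\begin{theorem}\label{t:threshold}
Let $N\ge3$ and $d\ge1$, and fix any masses. There are smooth radial pair potentials which satisfy \eqref{e:symbol} for every $\mu<\sqrt3-1$ and for which asymptotic completeness fails.
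\end{theorem}

The potentials miss \eqref{e:symbol} with $\mu=\sqrt3-1$ only by powers of a logarithm. We do not decide what happens at this exponent without logarithms.

Return to three particles. When $V=I=0$ and $1<\tau<d$, estimate \eqref{e:KY} shows that the Morawetz integral in the variable $x$ is finite for a dense set of data. For our potentials this is false even after all states in which particles 1 and 2 are bound have been discarded.

\begin{corollary}\label{c:Morawetz}
In the setting of Theorem \ref{t:main}, let $\tau\le1/\beta$. If
\[
\int_0^\infty\int_{\R^{2d}}|e^{-itH}\psi(x,y)|^2\,\frac{\mathrm{d}x\,\mathrm{d}y\,\mathrm{d}t}{\langle x\rangle^\tau}<\infty,
\]
then $\psi$ is orthogonal to $\operatorname{Ran}\Omega$. For $\beta=\sqrt3-1$ this covers all $\tau\le\frac{1+\sqrt3}{2}$.
\end{corollary}

We now explain the mechanism. At zero energy, a pair whose potential has size $|x|^{-\alpha}$ moves with speed at most $|x|^{-\alpha/2}$. Its diameter is therefore at most $t^{2/(2+\alpha)}=t^\beta$. The receding third particle contributes a dipole energy of size $|x|\,t^{-1-\beta}$, which is then on the border of integrability in $t$. This is the computation behind the theorems of Enss and Derezi\'nski. It looks wasteful, because a force of size $t^{-1-\beta}$ displaces a particle by only $t^{1-\beta}$, and this is less than the quantum spreading $t^{1/2}$.

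However, the response to a force depends on the mass. We build $V$ from a chain of wells separated by barriers whose tops lie at zero energy, tuned so that zero energy is the edge of a band. The effective mass at distance $r$ is then about $r^{\frac1\beta-2}$. A pair as light as this is confined by the dipole force, and it expands adiabatically as that force decays.

Two of the ingredients are not new. The idea of obtaining a new channel from a slowly dilating bound state of the dipole force is Yafaev's \cite{Yafaev96}, and our ansatz \eqref{e:a0} is of the same type as his. Light effective masses at the band edges of a chain of barriers are familiar from solid state physics \cite{KP,LK}. What we add is a realisation of such a medium, with the lightest mass that the decay rate permits, by a potential obeying symbol estimates. For one particle and potentials without such estimates, scattering can fail for quite different reasons; see the recent work of Becker and Yang \cite{BY}.

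\begin{overview}
Section \ref{s:potential} defines $V$ and states Theorem \ref{t:effective}, which identifies its effective dynamics. From that statement we deduce Theorems \ref{t:main} and \ref{t:threshold} and Corollary \ref{c:Morawetz} in Section \ref{s:main}. The results of Section \ref{s:potential} are proved in Section \ref{s:proofs}. Section \ref{s:further} shows that the new channel is stable under perturbations and computes the limiting distribution of the size of the pair.
\end{overview}

\section{The pair potential}\label{s:potential}

\begin{notation}
We write $A\lesssim B$ if $A\le CB$, and $A\approx B$ if $A\lesssim B\lesssim A$. In Sections \ref{s:potential} and \ref{s:proofs} the constants depend only on $\beta$ and the order of any derivative taken.
\end{notation}

For $r\ge3$ we use the two further radial variables
\[
\xi=r^{\frac1{2\beta}}\qquad\text{and}\qquad n=(\log r)^4,
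\]
and we regard a function of any one of $r,\xi,n$ as a function of the others. The effective equation will be written in $\xi$, and there will be one well per unit of $n$. Set
\[
\nu=\frac{\mathrm dn}{\mathrm d\xi}=\frac{8\beta(\log r)^3}{\xi},\qquad
k=\nu\,\frac{\mathrm dr}{\mathrm d\xi}=16\beta^2r^{-\alpha/2}(\log r)^3,
\]
so that
\begin{equation}\label{e:knu}
k\,\frac{\mathrm dn}{\mathrm dr}=\nu^2,\qquad\frac\nu k=\frac{\mathrm d\xi}{\mathrm dr}.
\end{equation}
For large integers $j$ let
\[
\rho_j=\exp(j^{1/4}),\qquad k_j=k(\rho_j),\qquad w_j=\rho_j(\log\rho_j)^{-10},\qquad K_j=k_{j-1}w_j.
\]
Since $\alpha<2$, the number $K_j$ grows like a positive power of $\rho_j$. In particular,
\[
k_j^{-1}\ll w_j\approx(\log\rho_j)^{-7}(\rho_{j+1}-\rho_j).
\]

Fix a smooth odd function $q$ with $q(z)=z$ on $[0,\frac12]$, $q\ge\frac12$ on $[\frac12,1]$ and $q=1$ on $[1,\infty)$. Fix also a smooth $\chi:\R\to[0,1]$ which vanishes on $(-\infty,\frac12]$ and equals $1$ on $[1,\infty)$. The $j$th barrier will be a translate of $-P_j^2$, where
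\[
P_j(r)=q(r/w_j)\big(k_{j-1}+(k_j-k_{j-1})\chi(r/w_j)\big),\qquad|r|\le w_j.
\]

\begin{proposition}\label{p:barrier}
For large $j$ there are $O_j,O_j'\in SO(2)$ and $\sigma_j=2+O(K_j^{-1})$ with the following property. Let $\phi$ solve $\phi''+P_j^2\phi=0$ on $[-w_j,w_j]$, and define the column vectors
\[
v_-=\big(k_{j-1}^{1/2}\phi,\,k_{j-1}^{-1/2}\phi'\big)^{T}(-w_j),\qquad v_+=\big(k_j^{1/2}\phi,\,k_j^{-1/2}\phi'\big)^{T}(w_j).
\]
Then
\[
v_+=O_j\begin{pmatrix}1&\sigma_j\\0&1\end{pmatrix}O_j'\,v_-
\qquad\text{and}\qquad
\int_{-w_j}^{w_j}|\phi|^2\dd r\lesssim\frac{w_j\log K_j}{k_j}\,|v_-|^2.
\]
\end{proposition}

We place the barriers so that the rotations cancel. Write
\[
\mathcal R(\theta)=\begin{pmatrix}\cos\theta&\sin\theta\\-\sin\theta&\cos\theta\end{pmatrix}.
\]
Fix a large $j_0$ and set $\theta_{j_0-1}(r)=k_{j_0-1}r$. For $j\ge j_0$, given the affine function $\theta_{j-1}$ of slope $k_{j-1}$, choose $r_j\in[\rho_j,\rho_j+2\pi/k_{j-1}]$ and then an affine function $\theta_j$ of slope $k_j$ so that
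\begin{equation}\label{e:tuning}
\mathcal R\big(\theta_{j-1}(r_j-w_j)\big)=(O_j')^{-1},\qquad\mathcal R\big(\theta_j(r_j+w_j)\big)=O_j.
\end{equation}
The barriers and the wells are the intervals
\[
\mathcal B_j=[r_j-w_j,r_j+w_j],\qquad\mathcal W_j=[r_j+w_j,r_{j+1}-w_{j+1}].
\]
Define $V_0(r)=-P_j(r-r_j)^2$ on $\mathcal B_j$, $V_0=-k_j^2$ on $\mathcal W_j$, and $V_0=-k_{j_0-1}^2$ to the left of $\mathcal B_{j_0}$. Then $V_0$ is smooth and $|V_0^{(l)}|\lesssim k_j^2w_j^{-l}$ on $\mathcal B_j\cup\mathcal W_j$.

Let $U$ be a smooth real function of $r$ which vanishes near $0$ and satisfies
\[
U=20\,\xi^{-2}-\nu^{1/2}\,\partial_\xi^2(\nu^{-1/2})\qquad\text{for }r\ge\rho_{j_0}.
\]
Then $|U^{(l)}(r)|\lesssim r^{-1/\beta-l}$, and $1/\beta>\alpha$. Hence the potential
\[
V(x)=V_0(|x|)+U(|x|)
\]
is smooth and satisfies \eqref{e:Vbound}.

We shall compare the operators
\[
h=-\partial_r^2+V_0+U\qquad\text{and}\qquad\cL=-\partial_\xi^2+20\,\xi^{-2}.
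\]
The comparison uses the carrier wave $u$ defined by
\[
u(r)=\Big(2\frac{\mathrm d\xi}{\mathrm dr}\Big)^{1/2}\cos\theta_j(r)\quad\text{on }\mathcal W_j,\ j\ge j_0,\qquad u=0\quad\text{elsewhere}.
\]
Note that
\begin{equation}\label{e:ubound}
\|ua\|_{L^2(\mathrm dr)}\le\sqrt2\,\|a\|_{L^2(\mathrm d\xi)}.
\end{equation}

\begin{theorem}\label{t:effective}
There are $Y_0>1$ and a linear map $\cJ$, taking $a\in C_c^\infty(Y_0/2,\infty)$ to a smooth compactly supported function of $r>0$, with the following properties. Suppose that $a$ is supported in $\{Y\le\xi\le4Y\}$ with $Y\ge Y_0$, and put
\[
\|a\|_Y=Y^{1/2}\max_{0\le l\le3}\|(\xi\partial_\xi)^la\|_\infty.
\]
Then $\cJ a$ is supported in $\{Y/2\le\xi\le8Y\}$, and
\begin{align}
\|\cJ a-ua\|_{L^2(\mathrm dr)}&\lesssim(\log Y)^{-3}\|a\|_Y,\label{e:J1}\\
\|h\cJ a-u\,\cL a\|_{L^2(\mathrm dr)}&\lesssim(\log Y)^{-3}\,Y^{-2}\|a\|_Y.\label{e:J2}
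\end{align}
The map has the form $\cJ a=\sum_ja|_{n=j}\,\phi_j$ with fixed functions $\phi_j\in C_c^\infty(0,\infty)$, so it commutes with differentiation in parameters. Furthermore, for every $\Phi\in L^1(0,\infty)$,
\begin{equation}\label{e:average}
\lim_{X\to\infty}\frac1X\int_0^\infty\Phi(\xi/X)\,u^2\dd r=\int_0^\infty\Phi(\xi)\dd\xi.
\end{equation}
\end{theorem}

\section{Proof of Theorem \ref{t:main}}\label{s:main}

Fix $f\in C_c^\infty(\Gamma)$. We construct an approximate solution of $i\partial_t\Psi=H\Psi$ in which $f$ is the amplitude for the direction $\omega=x/|x|$ and the velocity $\eta=y/t$. In this section $t$ is large, and constants may depend on $f$, $d$, $\kappa$ and $I$. Put
\[
s=\frac2{1+\beta}\in\Big(1,\frac43\Big),\qquad T=t(\log t)^{-s},\qquad\varepsilon=\frac{1-\beta}8,
\]
so that $R=R(t)=T^\beta$. Norms of functions of $(r,\omega,\eta)$ are taken in $L^2(\mathrm dr\,\mathrm d\omega\,\mathrm d\eta)$. When $d=1$, the measure $\mathrm d\omega$ is counting measure and $\Lambda=0$.

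We first sum the estimates of Theorem \ref{t:effective}. Given $\lambda=\lambda(t)>0$, we write $a\in\cS(\lambda)$ if the smooth function $a(t,\xi,\omega,\eta)$ is supported where
\[
(\omega,\eta)\in\operatorname{supp}f,\qquad t^{\frac12-2\varepsilon}\le\xi\le t^{\frac12+2\varepsilon},
\]
and, with $\zeta=\xi/T^{1/2}$,
\[
|(\xi\partial_\xi)^la|\lesssim\lambda\,T^{-1/4}\zeta^5(1+\zeta)^{-12}\qquad\text{for }0\le l\le3.
\]

\begin{lemma}\label{l:sum}
If $a\in\cS(\lambda)$ and $-2\le m\le2$, then
\begin{align}
\|r^m\cJ a\|&\lesssim\lambda R^m,\label{e:S1}\\
\|r^m(\cJ a-ua)\|&\lesssim\lambda R^m(\log t)^{-3},\label{e:S2}\\
\|h\cJ a-u\,\cL a\|&\lesssim\lambda T^{-1}(\log t)^{-3}.\label{e:S3}
\end{align}
\end{lemma}

\begin{proof}
Use a smooth dyadic partition of unity to write $a=\sum_Ya_Y$, with $a_Y$ supported in $[Y,4Y]$. Only terms with $\log Y\approx\log t$ occur. If $Y=\zeta T^{1/2}$, then $\|a_Y\|_Y\lesssim\lambda\zeta^{11/2}(1+\zeta)^{-12}$. Also $Y^{-2}=T^{-1}\zeta^{-2}$, and $r^m\approx R^m\zeta^{2\beta m}$ on the supports of $a_Y$ and $\cJ a_Y$. Apply \eqref{e:ubound}, \eqref{e:J1} and \eqref{e:J2} to each $a_Y$. The sums over $Y$ converge because $|2\beta m|<4$.
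\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
\emph{Step 1: the effective equation.} The operator $\cL+\xi^{2\beta}$ on $L^2(0,\infty)$ has compact resolvent. Let $\varphi$ be a real normalised eigenfunction, with eigenvalue $E$. The indicial roots at $0$ are $5$ and $-4$, so $\varphi=O(\xi^5)$ and $\varphi'=O(\xi^4)$ there. At infinity $\varphi$ and $\varphi'$ decay exponentially. Higher derivatives are controlled by the equation, and we obtain
\begin{equation}\label{e:phi}
|(\xi\partial_\xi)^l\varphi(\xi)|\le C_{l,M}\,\xi^5(1+\xi)^{-M}\qquad\text{for all }l,M\ge0.
\end{equation}

For $(\omega,\eta)\in\Gamma$ and $t\ge t_0(\eta):=e^4/|\eta|$, the radial component of the dipole field is
\[
F=\kappa\,\omega\cdot(\nabla I)(t\eta)
=\kappa\,\frac{\omega\cdot\eta}{|\eta|}\,(t|\eta|)^{-1-\beta}\big(\beta\log^2(t|\eta|)-2\log(t|\eta|)\big)>0.
\]
Define $X=F^{-1/(2+2\beta)}$. On $\operatorname{supp}f$ we have $X^2\approx T$, and every derivative of $\log X$ of positive order in the variables $(\log t,\omega,\eta)$ is bounded. With dots denoting $t$-derivatives, set
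\begin{equation}\label{e:a0}
a_0=X^{-1/2}\varphi(\xi/X)\exp\Big(i\frac{\dot X}{4X}\xi^2-iE\int_{t_0}^tX^{-2}\dd t'\Big).
\end{equation}
By scaling, $\varphi(\xi/X)$ is an eigenfunction of $\cL+F\xi^{2\beta}$ with eigenvalue $EX^{-2}$. The first order terms produced by the quadratic phase cancel those produced by the dilation, and one is left with
\begin{equation}\label{e:a0eq}
(i\partial_t-\cL-F\xi^{2\beta})a_0=-\frac{\ddot X}{4X}\,\xi^2a_0.
\end{equation}

Choose $\chi_0\in C_c^\infty(\frac12-2\varepsilon,\frac12+2\varepsilon)$ equal to $1$ on $[\frac12-\varepsilon,\frac12+\varepsilon]$, and let
\[
\chi_t(\xi)=\chi_0(\log\xi/\log t),\qquad a=f(\omega,\eta)\,\chi_t\,a_0.
\]
We have $|X\dot X|\lesssim T/t\le1$, and $\int_{t_0}^tX^{-2}\dd t'$ and its derivatives in $(\omega,\eta)$ are $O((\log t)^3)$. Together with \eqref{e:phi} this gives
\begin{equation}\label{e:aclass}
a\in\cS(1),\qquad\partial_ta\in\cS(T^{-1}),\qquad\partial_{\omega,\eta}^\gamma a\in\cS\big((\log t)^6\big)\quad\text{for }|\gamma|\le2.
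\end{equation}
By \eqref{e:a0eq},
\[
(i\partial_t-\cL-F\xi^{2\beta})a=-\frac{\ddot X}{4X}\xi^2a+f\,\big(i\partial_t\chi_t+\chi_t''+2\chi_t'\partial_\xi\big)a_0.
\]
The first term has norm $O(Tt^{-2})$ in $L^2(\mathrm d\xi)$. The second is $O(T^{-5/4}\zeta^3(1+\zeta)^{-10})$ and vanishes for $t^{-\varepsilon/2}\le\zeta\le t^{\varepsilon/2}$, so its norm is $O(t^{-1-\varepsilon})$.

Since $r=\xi^{2\beta}$, we may write
\begin{align*}
(i\partial_t-h-Fr)\cJ a&=u\,(i\partial_t-\cL-F\xi^{2\beta})a+i(\cJ-u)\partial_ta\\
&\quad-(h\cJ a-u\,\cL a)-Fr(\cJ a-ua).
\end{align*}
Now use \eqref{e:ubound}, \eqref{e:S2}, \eqref{e:S3}, \eqref{e:aclass} and the relation $FR\approx T^{-1}$. The result is
\begin{equation}\label{e:radialerror}
\|(i\partial_t-h-Fr)\cJ a\|\lesssim\frac1{t(\log t)^{s}}+\frac1{t(\log t)^{3-s}}.
\end{equation}
This is integrable at infinity, because $1<s<2$.

\emph{Step 2: the three-particle equation.} With $x=r\omega$, define the unitary map
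\[
(\mathcal U_tG)(x,y)=t^{-d/2}e^{i|y|^2/4t}\,r^{-(d-1)/2}\,G(r,\omega,y/t),
\]
and set
\[
\Sigma(t,\eta)=\int_{t_0}^tI(t'\eta)\dd t',\qquad G=e^{-i\Sigma}\cJ a,\qquad\Psi_f(t)=\mathcal U_tG.
\]
Then $\Psi_f(t)\in C_c^\infty(\R^{2d})$, and it depends smoothly on $t$. We have
\[
(i\partial_t+\Delta_y)\,\mathcal U_tG=\mathcal U_t(i\partial_t+t^{-2}\Delta_\eta)G.
\]
Writing $\Delta_x$ in polar coordinates, with $c_d=\frac14(d-1)(d-3)$, we find that
\begin{align}
\mathcal U_t^{-1}(i\partial_t-H)\Psi_f&=e^{-i\Sigma}(i\partial_t-h-Fr)\cJ a+r^{-2}(\Lambda-c_d)G+t^{-2}\Delta_\eta G\notag\\
&\quad-\big(I(t\eta+\kappa r\omega)-I(t\eta)-Fr\big)G.\label{e:fullerror}
\end{align}
The first term is bounded by \eqref{e:radialerror}. Since $\Sigma$ does not depend on $\omega$, \eqref{e:S1} and \eqref{e:aclass} give
\[
\|r^{-2}(\Lambda-c_d)G\|\lesssim R^{-2}(\log t)^6.
\]
The first two $\eta$-derivatives of $\Sigma$ are $O(t^{1-\beta}(\log t)^2)$, so
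\[
\|t^{-2}\Delta_\eta G\|\lesssim t^{-2\beta}(\log t)^6.
\]
Both bounds are integrable, because $\beta>\frac12$.

On the support of $G$ we have $r\lesssim t^{\beta(1+4\varepsilon)}=o(t)$. Taylor's formula and \eqref{e:S1} therefore bound the last term of \eqref{e:fullerror} by a multiple of
\[
t^{-2-\beta}(\log t)^2\,\|r^2G\|\lesssim t^{\beta-2}(\log t)^2.
\]
This is integrable, because $\beta<1$. We conclude that $\|(i\partial_t-H)\Psi_f\|$ tends to zero and is integrable at infinity.

\emph{Step 3: the wave operator.} By Step 2, the derivative of $e^{itH}\Psi_f(t)$ is integrable in norm. So the limit
\[
\Omega f=\lim_{t\to\infty}e^{itH}\Psi_f(t)
\]
exists, and it is linear in $f$. By \eqref{e:S2} and \eqref{e:ubound},
\begin{equation}\label{e:leading}
\|G-e^{-i\Sigma}f\,u\,a_0\|\to0.
\end{equation}
Hence \eqref{e:average}, with $\Phi=\varphi^2$, and dominated convergence give $\|\Omega f\|=\|f\|$. Thus $\Omega$ extends to an isometry on $L^2(\Gamma)$.

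To prove (i), differentiate at fixed $y$:
\[
i\partial_t\Psi_f=\mathcal U_t\Big(\frac{|\eta|^2}4G+i\Big(\partial_t-\frac\eta t\cdot\nabla_\eta-\frac d{2t}\Big)G\Big).
\]
The second term tends to zero in norm, by \eqref{e:S1}, \eqref{e:aclass} and the bounds on $\Sigma$. Combined with Step 2, this shows that $H\Psi_f-\Psi_{|\eta|^2f/4}\to0$. Since $H$ is closed, $\Omega f$ lies in its domain and $H\Omega f=\Omega(|\eta|^2f/4)$. The space $C_c^\infty(\Gamma)$ is invariant under multiplication by $e^{-it|\eta|^2/4}$, so $e^{itH}\Omega e^{-it|\eta|^2/4}f$ has zero derivative in $t$. Assertion (i) follows by density.

For $f\in C_c^\infty(\Gamma)$, estimate \eqref{e:S1} with $m=\pm1$ gives
\[
\big\|\mathbf 1_{\{|x|/R\notin[1/M,M]\}}\Psi_f(t)\big\|\lesssim M^{-1}.
\]
This proves (ii) for $\psi=\Omega f$, and the general case again follows by density.

\emph{Step 4: orthogonality.} Let $\Pi_t$ be the indicator function of $\{t^{1/2}\le|x|\le t^\beta\}$. We have $R/t^{1/2}\to\infty$ and $R/t^\beta\to0$, so (ii) implies
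\begin{equation}\label{e:window}
\|(1-\Pi_t)e^{-itH}\psi\|\to0\qquad\text{for }\psi\in\operatorname{Ran}\Omega.
\end{equation}
The flow preserves inner products. To prove (iii) it therefore suffices to show that
\begin{equation}\label{e:dichotomy}
\|\Pi_te^{-itH}\psi'\|\to0
\end{equation}
whenever $\psi'$ is an eigenfunction or satisfies \eqref{e:channel}.

This is clear for eigenfunctions. It is also clear if particles 1 and 2 lie in the same cluster, since $x$ is then a linear function of the internal variables, whose distribution in the comparison state does not depend on $t$.

In the remaining case, $x$ is the sum of a linear function of the internal variables and $L\mathbf z$, where $L$ is a nonzero linear map. Use the unitary Fourier transform. For each vector $\mathbf v$,
\begin{align*}
\int e^{i\mathbf v\cdot\mathbf z/t}\,|e^{-iS(t,D_{\mathbf z})}g|^2\dd\mathbf z
&=\int e^{iS(t,\mathbf p)-iS(t,\mathbf p-\mathbf v/t)}\,\widehat g(\mathbf p-\mathbf v/t)\,\overline{\widehat g(\mathbf p)}\dd\mathbf p\\
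&\longrightarrow\int e^{2i\mathbf v\cdot\mathbf p}\,|\widehat g(\mathbf p)|^2\dd\mathbf p.
\end{align*}
So the distribution of $x/t$ converges weakly to the image of $|\widehat g|^2\dd\mathbf p$ under $2L$, multiplied by $\|\psi_{\mathrm{int}}\|^2$. This measure has no atom at $0$. As $\beta<1$, \eqref{e:dichotomy} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:threshold} and Corollary \ref{c:Morawetz}]
Take $\beta=\sqrt3-1$, so that $\alpha=\beta$. Then $V$ and $I$ satisfy \eqref{e:symbol} for all $\mu<\sqrt3-1$, and Theorem \ref{t:main}(iii) proves Theorem \ref{t:threshold} for $N=3$.

For $N>3$, let all other pair potentials vanish. The evolution is the tensor product of the three-particle evolution with a free one, so the states $\Omega f\otimes g$ satisfy \eqref{e:window}. The proof of \eqref{e:dichotomy} is valid for any $N$. These states are therefore orthogonal to all eigenfunctions and all channels.

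For the corollary, note that $\langle x\rangle^{-\tau}\gtrsim t^{-1}\Pi_t$ when $\tau\le1/\beta$ and $t\ge1$. The hypothesis thus gives
\[
\int_1^\infty\|\Pi_te^{-itH}\psi\|^2\,\frac{\mathrm dt}t<\infty.
\]
Hence $\Pi_te^{-itH}\psi\to0$ along a sequence of times tending to infinity. By \eqref{e:window}, $\psi$ is orthogonal to $\operatorname{Ran}\Omega$.
\end{proof}

\section{Proofs of Proposition \ref{p:barrier} and Theorem \ref{t:effective}}\label{s:proofs}

Proposition \ref{p:barrier} is a form of the classical fact that a parabolic barrier transmits half of the incident flux at the energy of its top \cite{Kemble}.

\begin{proof}[Proof of Proposition \ref{p:barrier}]
We may assume that $\phi$ is real. Put $K=K_j$, $z=r/w_j$ and $P=P_j/k_{j-1}$. The equation becomes
\[
\phi_{zz}+K^2P^2\phi=0\qquad\text{on }[-1,1].
\]
We have $P=z$ for $|z|\le\frac12$. For $\frac12\le|z|\le1$ we have $|P|\approx1$, and $P_z$, $P_{zz}$ are bounded uniformly in $j$. Consider the action
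\[
\mathcal A=K|P|\phi^2+\frac{\phi_z^2}{K|P|},\qquad\text{for which }\mathcal A(\pm1)=w_j|v_\pm|^2.
\]
On $\frac12\le|z|\le1$,
\[
\mathcal A_z=\frac{P_z}P\Big(K|P|\phi^2-\frac{\phi_z^2}{K|P|}\Big)=-\frac{P_z}{KP|P|}\,(\phi\phi_z)_z.
\]
The first expression shows that $\mathcal A$ varies by a bounded factor on each of these two intervals. Integrating the second by parts and using $|\phi\phi_z|\le\mathcal A/2$, we obtain
\[
\mathcal A(\pm1)=\mathcal A(\pm\tfrac12)\big(1+O(K^{-1})\big).
\]

On $|z|\le\frac12$ put $\varsigma=K^{1/2}z$, so that $\phi_{\varsigma\varsigma}+\varsigma^2\phi=0$ and $\mathcal A=K^{1/2}(|\varsigma|\phi^2+|\varsigma|^{-1}\phi_\varsigma^2)$. The general solution is
\[
\phi=|\varsigma|^{1/2}\Big(c_1J_{-1/4}(\varsigma^2/2)+c_2\operatorname{sgn}(\varsigma)\,J_{1/4}(\varsigma^2/2)\Big).
\]
Write $|c|^2=c_1^2+c_2^2$. The standard asymptotic expansions of Bessel functions \cite[Chapter VII]{Watson}, which may be differentiated, give
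\[
\phi=\frac2{\sqrt{\pi|\varsigma|}}\Big(c_1\cos\Big(\frac{\varsigma^2}2-\frac\pi8\Big)\pm c_2\cos\Big(\frac{\varsigma^2}2-\frac{3\pi}8\Big)+O(|c|\varsigma^{-2})\Big)
\]
as $\varsigma\to\pm\infty$. The two phases differ by $\pi/4$. Evaluating at $\varsigma=\pm\frac12K^{1/2}$, we get
\begin{equation}\label{e:action}
w_j|v_\pm|^2=\frac4\pi K^{1/2}\big(c_1^2+c_2^2\pm\sqrt2\,c_1c_2\big)\big(1+O(K^{-1})\big).
\end{equation}

Let $\mathbf M$ be the matrix with $v_+=\mathbf Mv_-$. Constancy of the Wronskian gives $\det\mathbf M=1$. By \eqref{e:action},
\[
\|\mathbf M\|^2=\frac{2+\sqrt2}{2-\sqrt2}+O(K^{-1}),\qquad\text{so}\qquad\|\mathbf M\|=1+\sqrt2+O(K^{-1}).
\]
Set $\sigma_j=\|\mathbf M\|-\|\mathbf M\|^{-1}=2+O(K^{-1})$. The shear with entry $\sigma_j$ has the same singular values as $\mathbf M$. By the singular value decomposition in $SL(2,\R)$, the two matrices differ by a rotation on each side. This is the first assertion.

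For the second, we have $\phi^2\lesssim|c|^2(1+|\varsigma|)^{-1}$ on $|z|\le\frac12$ and $\phi^2\lesssim\mathcal A/K\lesssim|c|^2K^{-1/2}$ elsewhere. Using \eqref{e:action} once more,
\[
\int\phi^2\dd r\lesssim w_j|c|^2K^{-1/2}\log K\lesssim\frac{w_j^2\log K}K\,|v_-|^2\approx\frac{w_j\log K}{k_j}\,|v_-|^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:effective}]
On $\mathcal W_j$, the solutions of $-\phi''+V_0\phi=0$ are
\[
\phi=k_j^{-1/2}(A\cos\theta_j+B\sin\theta_j),
\]
and then $(k_j^{1/2}\phi,k_j^{-1/2}\phi')^T=\mathcal R(\theta_j)(A,B)^T$. By Proposition \ref{p:barrier} and \eqref{e:tuning}, continuing a solution from $\mathcal W_{j-1}$ to $\mathcal W_j$ changes its coefficients by
\begin{equation}\label{e:shear}
(A,B)\longmapsto(A+\sigma_jB,\,B).
\end{equation}

\emph{Definition of $\cJ$.} Let $L_j=\rho_{j+1}-\rho_j$. The length of $\mathcal W_j$ is $L_j(1+O((\log\rho_j)^{-7}))$. By mollifying a piecewise linear function we obtain a smooth $g_j:\mathcal W_j\to[0,1]$, equal to $0$ near the left endpoint and to $1$ near the right endpoint, such that
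\[
|g_j'|\lesssim L_j^{-1},\qquad|g_j''|\lesssim(L_jw_j)^{-1},
\]
and
\[
g_j'=L_j^{-1}\big(1+O((\log\rho_j)^{-7})\big)\qquad\text{on }\mathcal W_j^\circ.
\]
Here $\mathcal W_j^\circ$ is the set of points of $\mathcal W_j$ at distance more than $w_j$ from its endpoints.

Given $a$, let $b=(2\nu)^{1/2}a$, regarded as a function of $n$, and put
\[
A_j=b(j),\qquad B_j=\frac{A_j-A_{j-1}}{\sigma_j}.
\]
On $\mathcal W_j$ define
\[
\cJ a=k_j^{-1/2}\big(A_j\cos\theta_j+B(r)\sin\theta_j\big),\qquad B(r)=B_j+(B_{j+1}-B_j)g_j(r).
\]
Just to the left of $\mathcal B_j$, this function solves $-\phi''+V_0\phi=0$ with coefficients $(A_{j-1},B_j)$. Just to the right, it solves the same equation with coefficients $(A_j,B_j)$. By \eqref{e:shear} these are restrictions of a single solution, and we define $\cJ a$ on $\mathcal B_j$ to be that solution. We set $\cJ a=0$ to the left of $\mathcal W_{j_0}$. For $Y_0$ large, $\cJ a$ is then smooth and has the stated form and support.

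\emph{Sizes.} Let $a$ be supported in $[Y,4Y]$. Put
\[
\ell=\log Y,\qquad b_*=\ell^{3/2}Y^{-1}\|a\|_Y,\qquad D=\{r:Y/2\le\xi\le8Y\}.
\]
On $D$ we have $\nu\approx\ell^3/Y$ and $\partial_n=(8\beta)^{-1}(\log r)^{-3}\xi\partial_\xi$. Hence
\begin{equation}\label{e:b}
|\partial_n^lb|\lesssim\ell^{-3l}b_*\qquad\text{for }0\le l\le3.
\end{equation}
By \eqref{e:knu},
\begin{equation}\label{e:bnorm}
\int_Db_*^2\,k^{-1}\dd r=b_*^2\int_{Y/2}^{8Y}\frac{\mathrm d\xi}\nu\approx\|a\|_Y^2.
\end{equation}
The function $k$ varies by a bounded factor on $D$. The part of $D$ outside the sets $\mathcal W_j^\circ$ has relative measure $O(\ell^{-7})$. On each well which meets $D$,
\begin{equation}\label{e:slow}
|n-j|\le2,\qquad k_j=k\big(1+O(\ell^{-3})\big),\qquad L_j^{-1}=\frac{\mathrm dn}{\mathrm dr}\big(1+O(\ell^{-3})\big).
\end{equation}
For these $j$ we also have $\log K_j\approx\ell$, so $K_j^{-1}$ is smaller than any power of $\ell^{-1}$.

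\emph{Proof of \eqref{e:J1}.} By \eqref{e:b}, both $A_j-b$ and $B$ are $O(\ell^{-3}b_*)$ on $\mathcal W_j$. By \eqref{e:knu}, $ua=k^{-1/2}b\cos\theta_j$ there. Thus
\[
|\cJ a-ua|\lesssim\ell^{-3}b_*k^{-1/2}\qquad\text{on the wells},
\]
and \eqref{e:bnorm} bounds their contribution. On the barriers $u=0$, and Proposition \ref{p:barrier} gives
\[
\sum_j\int_{\mathcal B_j}|\cJ a|^2\dd r\lesssim\ell\sum_{\mathcal B_j\cap D\neq\emptyset}b_*^2\,\frac{w_j}{k_j}\lesssim\ell^{-6}\|a\|_Y^2.
\]
This proves \eqref{e:J1}.

\emph{Proof of \eqref{e:J2}.} The function $(-\partial_r^2+V_0)\cJ a$ vanishes on the barriers. On $\mathcal W_j$ it equals
\[
-k_j^{-1/2}\big(2k_jB'\cos\theta_j+B''\sin\theta_j\big).
\]
Since $\sigma_j=2+O(K_j^{-1})$, Taylor's formula and \eqref{e:b} give
\[
B_{j+1}-B_j=\tfrac12\,\partial_n^2b+O(\ell^{-9}b_*)\qquad\text{throughout }\mathcal W_j.
\]
By \eqref{e:knu} and \eqref{e:slow}, $k_j/L_j=\nu^2(1+O(\ell^{-3}))$, and $\nu^2\approx\ell^6Y^{-2}$. Therefore
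\[
2k_jB'=\nu^2\partial_n^2b+O(\ell^{-3}Y^{-2}b_*)\qquad\text{on }\mathcal W_j^\circ.
\]
On the whole of $\mathcal W_j$,
\[
|k_jB'|+|\nu^2\partial_n^2b|\lesssim Y^{-2}b_*,\qquad|B''|\lesssim K_j^{-1}Y^{-2}b_*.
\]
Next, $\nu^2\partial_n^2=\nu\,\partial_\xi\,\nu^{-1}\partial_\xi$, from which
\[
-\nu^2\partial_n^2b=(2\nu)^{1/2}\big(-\partial_\xi^2a+\nu^{1/2}\partial_\xi^2(\nu^{-1/2})\,a\big)=(2\nu)^{1/2}(\cL-U)a.
\]
We combine these facts with \eqref{e:bnorm}, treating $\mathcal W_j^\circ$ and $\mathcal W_j\setminus\mathcal W_j^\circ$ separately. This yields
\[
\big\|(-\partial_r^2+V_0)\cJ a-u\,(\cL-U)a\big\|_{L^2(\mathrm dr)}\lesssim\big(\ell^{-3}+\ell^{-7/2}\big)Y^{-2}\|a\|_Y.
\]
Finally $|U|\lesssim Y^{-2}$ on $D$, so \eqref{e:J1} controls $U(\cJ a-ua)$. This proves \eqref{e:J2}.

\emph{Proof of \eqref{e:average}.} On $\mathcal W_j$ we have $u^2\dd r=(1+\cos2\theta_j)\dd\xi$. Since $k_jL_j\to\infty$ and $w_j/L_j\to0$, the ratio of the masses which $u^2\dd r$ and $\mathrm d\xi$ give to $[\rho_j,\rho_{j+1}]$ tends to $1$. Also $\rho_{j+1}/\rho_j\to1$. This proves \eqref{e:average} for continuous $\Phi$ with compact support in $(0,\infty)$. The general case follows from $u^2\dd r\le2\dd\xi$.
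\end{proof}

\section{Further results}\label{s:further}

The choice $V_{23}=0$ was made only for simplicity, and the behaviour of the potentials on bounded sets is irrelevant. In the coordinates of \eqref{e:H}, the vector $x_2-x_3$ is a multiple of $y-\kappa'x$ for some $\kappa'>0$.

\begin{theorem}\label{t:stable}
Conclusions \textup{(i)--(iii)} of Theorem \ref{t:main} hold, with a new isometry $\Omega$, for
\[
H+W_{12}(x)+W_{13}(y+\kappa x)+W_{23}(y-\kappa'x).
\]
Here $W_{12}$ is any real measurable function with $|W_{12}(x)|\le C\langle x\rangle^{-1/\beta-\delta}$ for some $\delta>0$, and $W_{13}$, $W_{23}$ are any real functions satisfying \eqref{e:symbol} for some $\mu>\beta$.
\end{theorem}

\begin{proof}
We may assume that $1/\beta+\delta\le2$ and $\mu<1$. Replace $I$ by $I+W_{13}+W_{23}$ in the definition of $\Sigma$, and leave $F$ unchanged. The bounds on $\Sigma$ are unaffected. By \eqref{e:S1}, the additional terms in \eqref{e:fullerror} have norm
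\[
O\big(R^{-1/\beta-\delta}+R\,t^{-1-\mu}\big),
\]
which is integrable. Steps 3 and 4 are unchanged.
\end{proof}

The size of the pair in the new channel has an explicit limit law. Let
\[
c(\omega,\eta)=\big(\kappa\beta\,(\omega\cdot\eta)\,|\eta|^{-2-\beta}\big)^{-\frac\beta{1+\beta}}.
\]

\begin{proposition}\label{p:law}
For $f\in L^2(\Gamma)$ and every bounded continuous function $\Phi$ on $[0,\infty)$,
\[
\lim_{t\to\infty}\int_{\R^{2d}}\Phi\Big(\frac{|x|}{R(t)}\Big)|e^{-itH}\Omega f|^2\dd x\dd y
=\int_\Gamma\int_0^\infty\Phi\big(c(\omega,\eta)\,\xi^{2\beta}\big)\,\varphi(\xi)^2\,|f|^2\dd\xi\dd\omega\dd\eta.
\]
Moreover, orthogonal eigenfunctions $\varphi$ of $\cL+\xi^{2\beta}$ give isometries $\Omega$ with orthogonal ranges.
\end{proposition}

\begin{proof}
It suffices to consider $f\in C_c^\infty(\Gamma)$. The formula for $F$ shows that $X^{2\beta}/R\to c(\omega,\eta)$. The limit law now follows from \eqref{e:leading}, \eqref{e:average} and dominated convergence.

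In the inner product of the approximate solutions built from two eigenfunctions $\varphi_1$ and $\varphi_2$, the quadratic phases cancel, and the remaining phases do not depend on $\xi$. By \eqref{e:leading}, and \eqref{e:average} applied to $\varphi_1\varphi_2$, this inner product tends to zero.
\end{proof}

In particular, in every dimension the states missed by the usual wave operators carry absolutely continuous spectrum of infinite multiplicity on all of $[0,\infty)$.

\begin{remark}
For $\beta<\frac23$ we have $\alpha>1$, so the potential $V$ is of short range and $I$ is the only long-range interaction. At $\beta=\frac23$ the potential $V$ has Coulomb size, up to logarithms. As $\beta$ decreases to $\frac12$, the exponent $\alpha$ increases to $2$ and the gain in effective mass disappears. This is the end of the range treated in \cite{Yafaev96}.
\end{remark}

\end{document}
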